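\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\One}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand*\di{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{remark*}{Remark}
\newtheorem*{notation*}{Notation}

\begin{document}

\title[Optimality of random quantizers under Ricci bounds]{Optimality of random quantizers under Ricci curvature bounds via almost isoperimetric sets}
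\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zador's theorem describes the quantization error on a Riemannian manifold through an unknown Euclidean constant, and only at scales where the manifold looks flat. We determine the quantization error of high-dimensional manifolds for a finite number of points, with no control on sectional curvature or injectivity radius. Suppose that a closed $d$-dimensional manifold has nonnegative Ricci curvature, and that its balls at the scale of the quantizer have comparable volumes, growing with an exponent close to $d$. We show that independent samples from a suitable distribution then match the optimal quantizer up to a factor $1+o(1/d)$. When the balls have equal volumes, this gives an explicit formula for the error.

These results follow from a dimension-free correlation inequality. On a weighted manifold with nonnegative Bakry--\'Emery curvature, almost isoperimetric sets of total measure $t$ cover at most $1-e^{-t}+o(1)$, provided that the isoperimetric profile is almost linear over a long range of volumes.
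\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
Let $\mu$ be a probability measure on a metric space $X$, and let $p\in[1,\infty)$. The $N$th \emph{quantization error} of order $p$ is
\[
V_{N,p}(\mu):=\inf_{\#S\le N}V_p(\mu;S),\qquad V_p(\mu;S):=\int_X\dist(x,S)^p\di\mu(x).
\]
The simplest way to produce a set $S$ is to sample its points independently. The best error obtainable in this way is
\[
V^{\rm ran}_{N,p}(\mu):=\inf_\nu\ \E\,V_p(\mu;\{Y_1,\dots,Y_N\})\ \ge\ V_{N,p}(\mu),
\]
where $Y_1,\dots,Y_N$ are independent with law $\nu$.

The ratio of these two errors measures what is gained by fitting the points to one another. In dimension $d$ both scale like $N^{-p/d}$, so a constant factor in the number of points changes them by a factor $1+O(1/d)$. The relevant question is therefore whether the ratio is $1+o(1/d)$. We show that it is, under assumptions that involve only the Ricci curvature and the volumes of balls.

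\subsection{Historical notes}
Let $Q_p([0,1]^d):=\lim_N N^{p/d}V_{N,p}$ be the quantization coefficient of the uniform measure on the unit cube. It is known only for $d\le2$. Its value in higher dimensions is the subject of conjectures of Gersho \cite{Gersho} and of Conway and Sloane \cite{CS}. With $\omega_d$ the volume of the unit ball, Zador \cite{Zador} proved that
\begin{equation}\label{eq:zador}
\frac d{d+p}\ \le\ \omega_d^{p/d}\,Q_p([0,1]^d)\ \le\ \Gamma\Big(1+\frac pd\Big).
\end{equation}
The lower bound compares Voronoi cells with balls, and the upper bound uses random points. As $d\to\infty$, the gap between them amounts to a factor $e^{1-\gamma}\approx1.53$ in $N$, where $\gamma$ is Euler's constant.

Behind this gap is a question of Erd\H os, Few and Rogers \cite{EFR}: what proportion of space can equal balls of total density $t$ cover? Random balls cover $1-e^{-t}$, and for $t=1$ the upper bound in \cite{EFR} is about $0.92$. Hoehner and Kur \cite{HK} used \v Sid\'ak's inequality to show that $1-e^{-1}$ is asymptotically optimal for \emph{antipodal} families of $N$ caps on the sphere, when $N\to\infty$ and $\log N=o(\sqrt d)$. Theirs is the closest earlier result to ours, and the idea of comparing balls with Gaussian half-spaces appears there. For the optimization of the law $\nu$ under spherical symmetry, see \cite{PZ}.

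\subsection{Quantization on Riemannian manifolds}
If $\mu$ is the normalized volume of a closed $d$-dimensional manifold $M$, then
\begin{equation}\label{eq:zadorM}
\lim_{N\to\infty}N^{p/d}V_{N,p}(\mu)=Q_p([0,1]^d)\vol(M)^{p/d};
\end{equation}
see \cite{Kloeckner,Iacobelli}. Ayd{\i}n and Iacobelli \cite{AI} prove the corresponding formula on noncompact manifolds under a condition on covering growth. They estimate this growth from Ricci bounds, and they propose quantization on curvature-dimension spaces as a further direction.

In these works the curvature only controls the tails of the measure. The sharp constant comes from almost isometric charts, whose size a Ricci bound does not control. Our argument uses no charts, and it identifies the constant in high dimensions.

\subsection{Definitions and main results}
A \emph{weighted manifold} is a complete connected Riemannian manifold $M$ with a probability measure $\mu=e^{-\Psi}\vol$, where $\Psi$ is smooth. We write $\Ric_\Psi:=\Ric+\nabla^2\Psi$, and $\Per$ for the perimeter with respect to $\mu$. Throughout,
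\[
\eta=\eta(\eps):=\sqrt\eps\,\log(1/\eps).
\]
The basic result concerns arbitrary sets and does not involve the dimension.

\begin{theorem}[Poisson bound]\label{thm:sets}
There are absolute constants $\eps_0,C>0$ with the following property. Let $0<\eps\le\eps_0$ and $\theta>0$, and let $(M,\mu)$ be a weighted manifold with $\Ric_\Psi\ge-\eps\theta^2$. Let $E_1,\dots,E_N$ be Borel sets of positive measure such that, for each $i$,
\begin{itemize}
\item[(a)] $\Per(E_i)\le(1+\eps)\,\theta\,\mu(E_i)$;
\item[(b)] $\Per(F)\ge\theta\,\mu(F)$ for every Borel set $F$ with $\mu(F)\le e^{1/\eps^2}\mu(E_i)$.
\end{itemize}
Then, with $t:=\sum_i\mu(E_i)$,
\[
\mu\Big(\bigcup_iE_i\Big)\le1-e^{-t}+C\eta\,t .
\]
\end{theorem}

Such sets therefore cover essentially no more than independent events would. In particular, for $\eps$ below an absolute constant they cannot partition $M$. The curvature hypothesis holds, for instance, for every smooth log-concave measure on $\R^d$.

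For geodesic balls, (a) and (b) follow from a coarse condition on volume growth. In the remaining statements $M$ is closed and connected, $d$ is its dimension, and $\mu$ is its normalized volume.

\begin{defin}\label{def:growth}
Set $v(r):=\max_x\mu(B_r(x))$. We say that $M$ has \emph{$\eps$-maximal growth at scale $r$} if
\[
\mu(B_{r/\eps}(x))\ge\Big(\frac{1-\eps}{\eps}\Big)^{d}v(r)\qquad\text{for all }x\in M.
\]
\end{defin}

This allows an exponentially large loss, $(1-\eps)^d$, against Euclidean growth.

\begin{example}
Suppose $\Ric\ge0$ and $\vol B_R(x)\ge(1-\eps)^d\omega_dR^d$ for all $x$. By the Bishop--Gromov theorem, $M$ has $\eps$-maximal growth at every scale $r\le\eps R$.

Collapse is also allowed. Let $M$ be the product of a large flat torus with any compact homogeneous space of nonnegative Ricci curvature and dimension $k\le\eps d/\log(1/\eps)$. Dilating the torus coordinate gives $\mu(B_{r/\eps})\ge\eps^{k-d}\mu(B_r)$, so the condition holds whatever the size and curvature of the second factor.
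\end{example}

The next theorem says that every configuration can be replaced by an independent sample at almost no cost.

\begin{theorem}[Partial coverings]\label{thm:balls}
There are absolute constants $\eps_0,C>0$ with the following property. Let $0<\eps\le\eps_0$ and $d\ge\eps^{-3}$. Suppose that $\Ric\ge0$ and that $M$ has $\eps$-maximal growth at scale $r$. Given $a_1,\dots,a_N\in M$, set
\[
t(\rho):=\sum_i\mu(B_\rho(a_i)),\qquad u(\rho):=\mu\Big(M\setminus\bigcup_iB_\rho(a_i)\Big).
\]
Then there is a probability measure $\nu$ such that, whenever $|\log(\rho/r)|\le\eps/2$,
\begin{align}
u(\rho)&\ge e^{-t(\rho)}-C\eta\,t(\rho),\label{eq:poisson}\\
u(\rho)&\ge\int_Me^{-N\nu(B_\rho(x))}\di\mu(x)-C\eta\,t(\rho).\label{eq:resample}
\end{align}
\end{theorem}

The integral in \eqref{eq:resample} is at least the expected measure left uncovered by $N$ balls with independent centers of law $\nu$. By \eqref{eq:poisson}, and for small $\eps$, every packing of $M$ by balls of radius $r$ has density $O(\eta)$, and every covering has density at least $\frac13\log(1/\eps)$.

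Integrating over the radius gives our result on quantization.

\begin{theorem}[Quantization]\label{thm:quant}
For $p,A\in[1,\infty)$ there are constants $\eps_0,C>0$, depending only on $p$ and $A$, with the following property. Let $0<\eps\le\eps_0$ and $d\ge\eps^{-3}$, and suppose $\Ric\ge0$. Let $N$ and $r$ be related by $v(r)=1/N$. Assume that $M$ has $\eps$-maximal growth at scale $r$, and that $\mu(B_r(x))\ge1/(AN)$ for all $x$. Then
\begin{equation}\label{eq:random}
V_{N,p}(\mu)\le V^{\rm ran}_{N,p}(\mu)\le\Big(1+\frac{C\eps^{1/5}}d\Big)V_{N,p}(\mu).
\end{equation}
Moreover,
\begin{equation}\label{eq:formula}
-\gamma-C\eps^{1/5}\ \le\ \frac dp\Big(\frac{V_{N,p}(\mu)}{r^p}-1\Big)\ \le\ -\gamma+\log A+C\eps^{1/5}.
\end{equation}
\end{theorem}

On a homogeneous space $A=1$, and \eqref{eq:formula} gives the error up to a factor $1+o(1/d)$ in terms of the volume function alone. The simplest case is the flat torus, with $\eps=d^{-1/3}$ and $N\to\infty$. By \eqref{eq:zadorM}, it shows that the upper bound in \eqref{eq:zador} is the sharp one.

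\begin{corol}
For fixed $p$, as $d\to\infty$,
\[
\omega_d^{p/d}\,Q_p([0,1]^d)=1-\gamma p/d+O(d^{-16/15}).
\]
\end{corol}

\begin{remark*}
Theorem \ref{thm:balls} needs some growth assumption, since two hemispheres cover a sphere. It also needs the Riemannian structure. A torus with the $\ell^\infty$ metric is a $\mathsf{CD}(0,d)$ space with maximal growth at small scales, and it can be tiled by balls. So the theorem does not extend to general curvature-dimension spaces.

We do not determine $Q_p([0,1]^d)$ in any fixed dimension, and we do not settle the conjectures of \cite{Gersho,CS}. The exponents of $\eps$ have not been optimized.
\end{remark*}

To prove Theorem \ref{thm:sets}, we run Brownian motion from a point $y$ for a time slightly longer than $\theta^{-2}$. Bismut's formula provides a single Gaussian vector, common to all $i$, whose correlation with the event of landing in $E_i$ is the gradient of the heat flow of $\One_{E_i}$. Assumptions (a) and (b) make this correlation almost as large as possible. Each event is then close to a Gaussian half-space of small measure, and a Gaussian correlation inequality applies. Half-spaces were detected through semigroups and barycenters in the stability theorems of Mossel and Neeman \cite{MN} and of Eldan \cite{Eldan}.

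\subsection{Organization}
Section \ref{sect:prel} collects facts about the heat semigroup and Gaussian half-spaces. Section \ref{sect:sets} proves Theorem \ref{thm:sets}. Section \ref{sect:balls} proves Theorems \ref{thm:balls} and \ref{thm:quant}. The Gaussian lemmas are proved in Appendix \ref{app:gauss}.

\section{Preliminaries}\label{sect:prel}

\begin{notation*}
The letters $C,c$ denote positive constants that may change from line to line. They are absolute except in Section \ref{sect:quant}. We write $\varphi$ and $\Phi$ for the standard Gaussian density and distribution function, and $I:=\varphi\circ\Phi^{-1}$.
\end{notation*}

We use the standard bounds
\begin{equation}\label{eq:I}
I(q)\le q\sqrt{2\log(1/q)}\quad(0<q<1),\qquad I(q)\ge cq\sqrt{\log(1/q)}\quad(0<q\le\tfrac12).
\end{equation}

\subsection{The heat semigroup}
Let $(M,\mu)$ be a weighted manifold with $\Ric_\Psi\ge-K$, where $K\ge0$. Let $P_T$ be the semigroup generated by $\frac12(\Delta-\nabla\Psi\cdot\nabla)$. It is conservative and preserves $\mu$. For a fixed $T>0$, put
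\[
\sigma:=\sqrt T\,e^{KT/2}.
\]
Let $X_s$ be the associated diffusion started at $y$. It is driven by a Brownian motion $W_s$ in $T_yM$.

\begin{theorem}[Bismut's formula {\cite{Bismut,EL}}; see {\cite[Ch.~2]{Wang}}]\label{thm:bismut}
There is an adapted process $Q_s$ of linear maps of $T_yM$, with $\|Q_s\|\le e^{Ks/2}$, such that for every bounded Borel function $f$,
\[
\nabla P_Tf(y)=\frac1T\,\E\Big[f(X_T)\int_0^TQ_s^*\di W_s\Big].
\]
\end{theorem}

\begin{theorem}[Bakry and Ledoux \cite{BL}]\label{thm:BL}
For smooth compactly supported $f\colon M\to[0,1]$,
\[
I(P_Tf)\le P_T\Big(\sqrt{I(f)^2+\sigma^2|\nabla f|^2}\Big).
\]
\end{theorem}

The constant in \cite{BL} is $(e^{KT}-1)/K$, which is at most $\sigma^2$. Recall that $\Per(E)$ is the infimum of $\liminf_k\int|\nabla f_k|\di\mu$ over such functions $f_k$ converging to $\One_E$ in $L^1(\mu)$. Integrating Theorem \ref{thm:BL} and passing to the limit gives
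\begin{equation}\label{eq:BL}
\int_MI(P_T\One_E)\di\mu\le\sigma\Per(E).
\end{equation}

We also need the comparison of the distance process with a Bessel process.

\begin{theorem}[Radial comparison; see {\cite[\S3.5]{Hsu}}]\label{thm:radial}
Suppose that $\Psi$ is constant and $\Ric\ge0$. Let $\xi$ be a standard Gaussian vector in $\R^d$, and let $e_1$ be a unit vector. Then for all $y,z\in M$ and $\rho>0$,
\[
P_T\One_{B_\rho(z)}(y)\ge g(\dist(y,z)),\qquad g(s):=\P\big(|se_1+\sqrt T\xi|<\rho\big).
\]
\end{theorem}

\subsection{Gaussian half-spaces}
The first lemma is a quantitative form of the Neyman--Pearson lemma.

\begin{lemma}\label{lem:NP}
Let $Z$ be a standard Gaussian variable, and let $A$ be an event of probability $q\in(0,1)$ on the same space. Choose $\kappa$ with $\P(Z>\kappa)=q$. Then $\delta:=I(q)-\E[Z\One_A]$ is nonnegative, and
\[
\P\big(A\setminus\{Z>\kappa\}\big)\le\sqrt{2I(q)\delta}.
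\]
\end{lemma}

The second is a one-sided substitute for \v Sid\'ak's inequality. We obtain it by applying Mulgund's tilting argument \cite{Mulgund} to unequal thresholds.

\begin{lemma}\label{lem:half}
Let $\xi$ be a standard Gaussian vector, let $e_1,\dots,e_N$ be arbitrary unit vectors, and let $\kappa_i\in\R$. With $q_i:=\P(\langle\xi,e_i\rangle>\kappa_i)$,
\[
\P\big(\langle\xi,e_i\rangle\le\kappa_i\text{ for all }i\big)\ge\exp\Big(-\sum_iq_i\Big)-C\sum_iq_i^{3/2}.
\]
\end{lemma}

\section{Proof of the Poisson bound}\label{sect:sets}

\subsection{A pointwise inequality}
We begin with an inequality for arbitrary sets. It uses only the curvature bound.

\begin{prop}\label{prop:point}
Suppose $\Ric_\Psi\ge-K$, and let $E_1,\dots,E_N$ be Borel sets with $0<\mu(E_i)<1$. Put $U:=M\setminus\bigcup_iE_i$ and
\[
f_i:=P_T\One_{E_i},\qquad\delta_i:=I(f_i)-\frac T\sigma|\nabla f_i|.
\]
Then, everywhere on $M$, we have $\delta_i\ge0$ and
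\begin{equation}\label{eq:point}
P_T\One_U\ge\exp\Big(-\sum_if_i\Big)-C\sum_if_i^{3/2}-\sum_i\sqrt{2I(f_i)\delta_i}.
\end{equation}
\end{prop}

\begin{proof}
Fix $y$, and let $W'$ be a Brownian motion in $T_yM$ independent of $W$. By a standard device, we complete Bismut's martingale to a Gaussian vector:
\[
\xi:=\frac1\sigma\int_0^TQ_s^*\di W_s+\frac1\sigma\int_0^T\big(e^{KT}\mathrm{Id}-Q_s^*Q_s\big)^{1/2}\di W_s'.
\]
The square root exists because $\|Q_s\|^2\le e^{KT}$. The vector $\xi$ is the final value of a continuous martingale whose quadratic covariation at time $s$ is $(s/T)\,\mathrm{Id}$. By L\'evy's characterization, $\xi$ is a standard Gaussian vector.

Let $A_i:=\{X_T\in E_i\}$, which has probability $f_i(y)\in(0,1)$. This event is determined by $W$, and the second integral has mean zero given $W$. Theorem \ref{thm:bismut} therefore gives
\[
\E[\One_{A_i}\xi]=\frac T\sigma\nabla f_i(y).
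\]
Let $e_i$ be the direction of $\nabla f_i(y)$, or any unit vector if the gradient vanishes. Choose $\kappa_i$ so that $H_i:=\{\langle\xi,e_i\rangle>\kappa_i\}$ has probability $f_i(y)$. By Lemma \ref{lem:NP}, $\delta_i(y)\ge0$ and $\P(A_i\setminus H_i)\le\sqrt{2I(f_i(y))\delta_i(y)}$. Finally,
\[
P_T\One_U(y)=\P\Big(\bigcap_iA_i^c\Big)\ge\P\Big(\bigcap_iH_i^c\Big)-\sum_i\P(A_i\setminus H_i),
\]
and Lemma \ref{lem:half} bounds the first term on the right.
\end{proof}

\subsection{Estimates on the error terms}
Under (a) and (b), the last two sums in \eqref{eq:point} are small on average.

\begin{prop}\label{prop:cox}
In the setting of Theorem \ref{thm:sets}, put $\Lambda:=128\log(1/\eps)$ and $T:=\Lambda/\theta^2$. Then
\[
\mu\Big(M\setminus\bigcup_iE_i\Big)\ge\int_M\exp\Big(-\sum_iP_T\One_{E_i}\Big)\di\mu-C\eta\,t .
\]
\end{prop}

\begin{proof}
Take $K=\eps\theta^2$. For $\eps_0$ small we have $KT=\eps\Lambda\le1$, so $\sigma\theta\le2\sqrt\Lambda$. Since $\Per(M)=0$, assumption (b) forces $\mu(E_i)<1$.

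Fix $i$, drop it from the notation, and write $m:=\mu(E)=\int f\di\mu$. By \eqref{eq:BL} and (a),
\begin{equation}\label{eq:intI}
\int I(f)\di\mu\le(1+\eps)\sigma\theta m\le C\sqrt\Lambda\,m.
\end{equation}

\emph{Small values of $f$.} Let $a:=e^{-1/\eps^2}$. Where $f\le\sqrt a$, \eqref{eq:I} gives $f\le C\eps I(f)$. Elsewhere $a\le\sqrt a\,f\le\eps f$. Hence
\begin{equation}\label{eq:tail}
\int\min(f,a)\di\mu\le C\eps\sqrt\Lambda\,m.
\end{equation}
For $s\ge a$, Markov's inequality gives $\mu(\{f>s\})\le m/a$, so (b) applies to $\{f>s\}$. By the coarea formula, for every $k\ge1$,
\begin{equation}\label{eq:coarea}
\int\big|\nabla(f-a)_+^k\big|\di\mu\ge\theta\int(f-a)_+^k\di\mu.
\end{equation}

\emph{The term $\delta$.} By \eqref{eq:coarea} with $k=1$ and \eqref{eq:tail},
\[
\int|\nabla f|\di\mu\ge\theta m\,(1-C\eps\sqrt\Lambda).
\]
Since $T/\sigma=\sigma e^{-\eps\Lambda}$, the first inequality in \eqref{eq:intI} yields
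\[
\int\delta\di\mu\le\sigma\theta m\Big[1+\eps-e^{-\eps\Lambda}\big(1-C\eps\sqrt\Lambda\big)\Big]\le C\eps\Lambda^{3/2}m.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:intI},
\begin{equation}\label{eq:err1}
\int\sqrt{2I(f)\delta}\di\mu\le C\sqrt\eps\,\Lambda\,m.
\end{equation}

\emph{The term $f^{3/2}$.} Because $\delta\ge0$, we have $|\nabla f|\le\sqrt e\,\theta\Lambda^{-1/2}I(f)$. Inserting this and \eqref{eq:I} into \eqref{eq:coarea} with $k=3/2$ gives
\[
\int(f-a)_+^{3/2}\di\mu\le\int4\Lambda^{-1/2}f^{3/2}\sqrt{\log(1/f)}\di\mu.
\]
By the choice of $\Lambda$, the integrand on the right is at most $\frac12f^{3/2}$ where $f\ge\eps^2$. It is at most $\frac12\eps f$ where $f<\eps^2$, since $s\log(1/s)$ increases on $(0,1/e)$. Also, $f^{3/2}\le(f-a)_+^{3/2}+\frac32\min(f,a)$. Absorbing $\frac12\int f^{3/2}\di\mu$ and using \eqref{eq:tail}, we obtain
\begin{equation}\label{eq:err2}
\int f^{3/2}\di\mu\le C\eps\sqrt\Lambda\,m.
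\end{equation}

To conclude, integrate \eqref{eq:point}, and sum \eqref{eq:err1} and \eqref{eq:err2} over $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
The function $\sum_iP_T\One_{E_i}$ has mean $t$. By Jensen's inequality, the integral in Proposition \ref{prop:cox} is at least $e^{-t}$.
\end{proof}

\section{Estimates under nonnegative Ricci curvature}\label{sect:balls}

In this section $M$ is closed, $\Ric\ge0$, $d\ge\eps^{-3}$, and $M$ has $\eps$-maximal growth at scale $r$. We take $\eps$ small enough whenever needed, and set
\[
\theta:=(1-3\eps)\,d/r.
\]

\subsection{From volume growth to isoperimetry}
The following lemma uses Gromov's proof of the L\'evy--Gromov inequality \cite[App.~C]{Gromov}.

\begin{lemma}\label{lem:iso}
If $\mu(F)\le e^{\eps d}v(r)$, then $\Per(F)\ge\theta\,\mu(F)$.
\end{lemma}

\begin{proof}
Let $m:=\mu(F)>0$. Definition \ref{def:growth} implies $m<1$. We may replace $F$ by a set of least perimeter among those of measure $m$.

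We use two standard facts about such a minimizer; see \cite[App.~C]{Gromov} or \cite[\S2]{Milman}. First, the regular part of $\partial F$ has constant mean curvature, say $(d-1)h$ with respect to the outer normal. Second, every point of $\partial F$ that is nearest to some point of $M\setminus\partial F$ is regular. The Heintze--Karcher inequality \cite{HKa} then applies on both sides of $\partial F$. Writing $F^R$ for the $R$-neighborhood of $F$, it gives
\begin{align*}
m&\le\Per(F)\int_0^\infty(1-hs)_+^{d-1}\di s,\\
\mu(F^R)&\le m+\Per(F)\int_0^R(1+hs)_+^{d-1}\di s.
\end{align*}
The first inequality shows that $h\le h_0:=\Per(F)/(dm)$. The second then gives $\mu(F^R)\le m(1+h_0R)^d$.

Take $R=r/\eps$. Since $F^R$ contains a ball of radius $R$, Definition \ref{def:growth} yields
\[
1+\frac{h_0r}\eps\ge\frac{1-\eps}\eps\,e^{-\eps}\ge\frac{1-2\eps}\eps .
\]
Thus $h_0\ge(1-3\eps)/r$, which is the claim.
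\end{proof}

The perimeter of $B_s(x)$ is at most the lower right derivative of $s\mapsto\mu(B_s(x))$. The Bishop--Gromov theorem therefore gives
\begin{equation}\label{eq:per}
\Per(B_s(x))\le\frac ds\,\mu(B_s(x)).
\end{equation}
It also gives $\mu(B_s(x))\le e^{\eps d}v(r)$ for $s\le re^\eps$, so Lemma \ref{lem:iso} applies to these balls. Consequently
\begin{equation}\label{eq:growth}
e^{\theta(s'-s)}\le\frac{\mu(B_{s'}(x))}{\mu(B_s(x))}\le\Big(\frac{s'}s\Big)^d\qquad\text{for }0<s\le s'\le re^\eps.
\end{equation}

\subsection{Partial coverings by balls}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
Let $|\log(\rho/r)|\le\eps/2$ and $E_i:=B_\rho(a_i)$. We check the hypotheses of Theorem \ref{thm:sets} with $5\eps$ in place of $\eps$. Condition (a) follows from \eqref{eq:per}, since $d/\rho\le(1+5\eps)\theta$. Condition (b) follows from Lemma \ref{lem:iso}, since $\mu(E_i)\le e^{\eps d/2}v(r)$ and $(5\eps)^{-2}\le\eps d/2$. This proves \eqref{eq:poisson}.

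Now put $\Lambda:=128\log(1/(5\eps))$ and $T:=\Lambda/\theta^2$. Neither depends on $\rho$. Let $\nu$ be the heat flow of the empirical measure at time $T$:
\[
\nu(F):=\frac1N\sum_iP_T\One_F(a_i).
\]
Define
\[
f_i(x):=P_T\One_{B_\rho(a_i)}(x),\qquad\tilde f_i(x):=P_T\One_{B_\rho(x)}(a_i),
\]
so that $N\nu(B_\rho(x))=\sum_i\tilde f_i(x)$. We have
\[
\exp\Big(-\sum_i\tilde f_i\Big)\le\exp\Big(-\sum_if_i\Big)+\sum_i(f_i-\tilde f_i)_+.
\]
By Proposition \ref{prop:cox}, it suffices to show that
\begin{equation}\label{eq:swap}
\int(f_i-\tilde f_i)_+\di\mu\le C\eps\Lambda\,\mu(E_i).
\end{equation}

By Theorem \ref{thm:radial}, both $f_i$ and $\tilde f_i$ are at least $g(\dist(a_i,\cdot))$. The function $g$ is smooth and decreases to zero. Since $\int f_i\di\mu=\mu(E_i)$, the left side of \eqref{eq:swap} is at most
\begin{equation}\label{eq:swap2}
\mu(E_i)-\int_0^\infty(-g'(s))\,\mu(B_s(a_i))\di s.
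\end{equation}

The Euclidean heat flow preserves mass, so $\int_0^\infty(-g'(s))s^d\di s=\rho^d$. For $l\ge0$ and $s=\rho e^{l/d}$ we have $s-\rho\ge\rho l/d\ge l/(2\theta)$. Projecting $\xi$ onto $e_1$ gives
\[
g(s)\le e^{-(s-\rho)^2/(2T)}\le e^{-l^2/(8\Lambda)}.
\]
Put $L:=16\Lambda$ and $\rho_1:=\rho e^{L/d}$. Then $\rho_1\le re^\eps$, and $g(\rho e^{l/d})\le e^{-2l}$ for $l\ge L$. Integration by parts gives
\[
\int_{\rho_1}^\infty(-g'(s))s^d\di s\le\rho^d\Big(e^{-L}+\int_L^\infty e^{-l}\di l\Big)\le\eps\rho^d.
\]
For $s\le\rho_1$, we use \eqref{eq:growth} twice, together with $\theta(\rho_1-\rho)\ge(1-4\eps)L$:
\[
\frac{\mu(B_s(a_i))}{s^d}\ge\frac{\mu(B_{\rho_1}(a_i))}{\rho_1^d}\ge e^{-4\eps L}\,\frac{\mu(E_i)}{\rho^d}.
\]
The integral in \eqref{eq:swap2} is therefore at least $(1-\eps)e^{-4\eps L}\mu(E_i)$. This proves \eqref{eq:swap}, and with it \eqref{eq:resample}.
\end{proof}

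\subsection{The quantization error}\label{sect:quant}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Constants may now depend on $p$ and $A$. Set
\[
\alpha:=\sqrt\eta,\qquad L:=\log\Big(\frac A\alpha\log\frac1\alpha\Big),\qquad\beta:=\alpha L\le C\eps^{1/5}.
\]
Each of $\eps L$, $e^{-L}$ and $\eta e^L$ is at most $C\beta$. We parametrize radii by $s(l):=r+l/\theta$. For $|l|\le L$ we have $|\log(s(l)/r)|\le\eps/2$. By \eqref{eq:growth}, the following hold for all $x$:
\begin{align}
N\mu(B_{s(l)}(x))&\le e^l&&\text{for }-\theta r<l\le0,\label{eq:V1}\\
N\mu(B_{s(l)}(x))&\ge e^l/A&&\text{for }0\le l\le\eps d/2,\label{eq:V2}\\
e^{l-C\beta}/A\le N\mu(B_{s(l)}(x))&\le e^{l+C\beta}&&\text{for }|l|\le L.\label{eq:V3}
\end{align}

For a set $S$ of $N$ points and a probability measure $\lambda$, put
\[
u_S(s):=\mu(\{\dist(\cdot,S)\ge s\}),\qquad u_\lambda(s):=\int_M\big(1-\lambda(B_s(x))\big)^N\di\mu(x).
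\]
The error $V_p(\mu;S)$, and the expected error of $N$ independent points with law $\lambda$, are given by
\begin{equation}\label{eq:layer}
r^p+\int_0^\infty ps^{p-1}\big(u(s)-\One_{s<r}\big)\di s
\end{equation}
with $u=u_S$ and $u=u_\lambda$ respectively. The range $s(-L)\le s\le s(L)$ contributes
\[
\frac{pr^p}d\big(J[u]+O(\beta)\big),\qquad J[u]:=\int_{-L}^L\big(u(s(l))-\One_{l<0}\big)\di l.
\]

\emph{Lower bound for arbitrary sets.} The range $s>s(L)$ contributes a nonnegative amount to \eqref{eq:layer}. By \eqref{eq:V1}, $1-u_S(s(l))\le e^l$ for $l\le0$, so the range $s<s(-L)$ contributes at least $-Ce^{-L}r^p/d$. Hence
\begin{equation}\label{eq:low}
V_p(\mu;S)\ge r^p+\frac{pr^p}d\big(J[u_S]-C\beta\big).
\end{equation}

\emph{Upper bound for random sets.} We claim that if $\lambda\ge\alpha\mu$, then
\begin{equation}\label{eq:up}
V^{\rm ran}_{N,p}(\mu)\le r^p+\frac{pr^p}d\big(J[u_\lambda]+C\beta\big).
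\end{equation}
The range $s<s(-L)$ contributes a nonpositive amount to \eqref{eq:layer}. Let $s_*:=s(\eps d/2)\le2r$. By \eqref{eq:V2} and the choice of $L$, the range $s(L)<s<s_*$ contributes at most
\[
\frac{Cr^p}d\int_L^\infty\exp(-\alpha e^l/A)\di l\le\frac{C\alpha r^p}d.
\]
Now let $s\ge s_*$. If $B_s(x)=M$, then $x$ contributes nothing to $u_\lambda(s)$. Otherwise there is a minimizing geodesic of length $s$ starting at $x$. Along it, $B_s(x)$ contains $\lfloor s/(4r)\rfloor$ disjoint balls of radius $2r$. It also contains $B_{s_*}(x)$. By \eqref{eq:V2},
\[
N\lambda(B_s(x))\ge\frac{\alpha s}{8Ar}\,e^{\eps d/2}\ge\frac{ds}r,
\]
where we used $\eps d\ge d^{2/3}$ and $\alpha\ge1/d$. So this range contributes at most $\int_r^\infty ps^{p-1}e^{-ds/r}\di s\le C\alpha r^p/d$. This proves \eqref{eq:up}.

\emph{Proof of \eqref{eq:formula}.} For $b\in\R$,
\[
\int_\R\big(\exp(-e^{l+b})-\One_{l<0}\big)\di l=-\gamma-b.
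\]
By \eqref{eq:poisson} and \eqref{eq:V3}, $u_S(s(l))\ge\exp(-e^{l+C\beta})-C\eta e^l$ for $|l|\le L$. Thus $J[u_S]\ge-\gamma-C\beta$ for every $S$. Also by \eqref{eq:V3}, $u_\mu(s(l))\le\exp(-e^{l-C\beta}/A)$, so $J[u_\mu]\le-\gamma+\log A+C\beta$. Now apply \eqref{eq:low}, and \eqref{eq:up} with $\lambda=\mu$.

\emph{Proof of \eqref{eq:random}.} Given $S$, take $\nu$ from Theorem \ref{thm:balls} and set $\lambda:=(1-\alpha)\nu+\alpha\mu$. For $z\ge0$ and $\alpha\le\frac12$ we have $e^{-(1-\alpha)z}\le e^{-z}+\alpha$. Hence \eqref{eq:resample} and \eqref{eq:V3} give
\[
u_\lambda(s(l))\le u_S(s(l))+\alpha+C\eta e^l\qquad\text{for }|l|\le L.
\]
Thus $J[u_\lambda]\le J[u_S]+C\beta$. By \eqref{eq:low} and \eqref{eq:up},
\[
V^{\rm ran}_{N,p}(\mu)\le V_p(\mu;S)+C\beta r^p/d.
\]
Take the infimum over $S$. Since $V_{N,p}(\mu)\ge r^p/2$ by \eqref{eq:formula}, this proves \eqref{eq:random}.
\end{proof}

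\appendix

\section{Auxiliary lemmas}\label{app:gauss}

\subsection{Events close to a half-space}

\begin{proof}[Proof of Lemma \ref{lem:NP}]
Let $H:=\{Z>\kappa\}$. Then $\E[Z\One_H]=\varphi(\kappa)=I(q)$. Since $\P(A)=\P(H)$,
\[
\delta=\E\big[(Z-\kappa)(\One_H-\One_A)\big]=\E\big[|Z-\kappa|\One_{A\triangle H}\big]\ge0.
\]
The events $A\setminus H$ and $H\setminus A$ have the same probability $w$. On at least one side of $\kappa$, the density of $Z$ is at most $\varphi(\kappa)$. The event lying on that side contributes at least
\[
\int_0^\infty(w-\varphi(\kappa)s)_+\di s=\frac{w^2}{2\varphi(\kappa)}
\]
to $\delta$, which gives the claim.
\end{proof}

\subsection{Intersections of half-spaces}
We use a centered form of the Gaussian correlation inequality. It is a case of the results of Nakamura and Tsuji \cite{NT} and of Milman, Nakamura and Tsuji \cite{MNT}. The statement below is \cite[Lemma~4.1]{Mulgund}.

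\begin{theorem}\label{thm:product}
Let $(Z_1,\dots,Z_N)$ be a centered Gaussian vector with unit variances, possibly degenerate. Let $\psi_i\colon\R\to[0,\infty)$ be bounded and log-concave, with $\E\psi_i(Z_i)>0$ and $\E[Z_i\psi_i(Z_i)]=0$. Then
\[
\E\prod_i\psi_i(Z_i)\ge\prod_i\E\psi_i(Z_i).
\]
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:half}]
If $\kappa_i<2$, then $q_i\le Cq_i^{3/2}$, and the index $i$ can be removed by a union bound. So we assume that all $\kappa_i\ge2$.

Following \cite[\S5]{Mulgund}, put $a(s):=\varphi(s)/\Phi(s)$ and $b(s):=s+a(s)$. For a standard Gaussian $Z$, we have $b(s)=\E[s-Z\mid Z\le s]$ and $b'(s)=\operatorname{Var}(Z\mid Z\le s)>0$. Also $b(s)\sim1/|s|$ as $s\to-\infty$. So $b$ is a diffeomorphism from $\R$ onto $(0,\infty)$.

Let $\psi_s(z):=e^{a(s)z}\One_{z\le b(s)}$. Completing the square shows that $\E[Z\psi_s(Z)]=0$ and $\E\psi_s(Z)=e^{G(b(s))}$, where $G$ is defined on $(0,\infty)$ by
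\[
G(b(s)):=\log\Phi(s)+\tfrac12a(s)^2.
\]
Differentiation gives $G'(b(s))=a(s)>0$. Hence $G$ increases to its limit $0$ at infinity. Moreover $G(0+)=-\infty$, because $G'(b)\sim1/b$ as $b\to0$.

Consider
\[
\mathcal G(w):=\sum_iG\big(\kappa_i+\langle w,e_i\rangle\big)-\tfrac12|w|^2
\]
on the open set where all the arguments of $G$ are positive. This set contains $0$, and $\mathcal G$ tends to $-\infty$ at its boundary and at infinity. Let $w$ be a maximizer, and define $s_i$ by $b(s_i)=\kappa_i+\langle w,e_i\rangle$. The condition $\nabla\mathcal G(w)=0$ reads $w=\sum_ia(s_i)e_i$. Shifting the Gaussian measure by $w$, we get
\[
\E\prod_i\psi_{s_i}(\langle\xi,e_i\rangle)=e^{|w|^2/2}\,\P\big(\langle\xi,e_i\rangle\le\kappa_i\text{ for all }i\big).
\]
By Theorem \ref{thm:product}, the probability on the right is at least
\[
e^{\mathcal G(w)}\ge e^{\mathcal G(0)}=\exp\sum_iG(\kappa_i).
\]

It remains to bound $G(\kappa)$ for $\kappa=b(s)\ge2$. Let $q:=1-\Phi(\kappa)$. Since $b(1)<2$, we have $s>1$, and so $a(s)\le2\varphi(s)$. It follows that
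\[
\tfrac12(\kappa^2-s^2)=sa(s)+\tfrac12a(s)^2\le1,
\]
and hence $\varphi(s)\le e\varphi(\kappa)=eI(q)$. The number $z:=1-\Phi(s)$ satisfies $z\le\varphi(s)\le\frac12$ and $z\le q+a(s)\varphi(s)$. Using \eqref{eq:I},
\[
G(\kappa)\ge\log(1-z)\ge-z-z^2\ge-q-CI(q)^2\ge-q-Cq^{3/2}.
\]
The lemma follows from $e^{-x-y}\ge e^{-x}-y$ for $x,y\ge0$.
\end{proof}

\end{document}
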